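\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bi}{\bm i}
\newcommand{\bj}{\bm j}
\newcommand{\bk}{\bm k}
\newcommand{\PS}{\mathsf{PSPACE}}
\newcommand{\Gap}{\mathsf{GapP}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[The complexity of the decomposition number problem]{The complexity of the decomposition number problem for Ariki-Koike algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that computing the formal characters of the simple modules of Ariki-Koike algebras is $\PS$-complete in every fixed positive characteristic. This holds already for Iwahori-Hecke algebras of type $A$, and also for the symmetric groups $\mathfrak S_n$ in varying characteristic $p>\sqrt n$. It follows that the decomposition numbers of these algebras have no combinatorial formula, even one with signs, unless $\mathsf{PP}=\PS$.
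\end{abstract}
\maketitle

\section{Introduction}

The Ariki-Koike algebras \cite{AK} deform the group algebras of the complex reflection groups $G(r,1,n)$. For $r=1$ they are the Iwahori-Hecke algebras of type $A$, which include the group algebras of the symmetric groups. They have \emph{Specht modules} $S^{\bm\lambda}$, whose characters are known, and their simple modules $D^{\bm\mu}$ are the heads of certain Specht modules. The \emph{decomposition number problem} asks for the multiplicities $[S^{\bm\lambda}:D^{\bm\mu}]$. Equivalently, it asks for the formal characters of the simple modules, that is, for the dimensions of the simultaneous generalised eigenspaces $D^{\bm\mu}_{\bi}$ of the Jucys-Murphy elements.

In characteristic zero the answer is given by a canonical basis \cite{Ar}, which can be computed recursively \cite{LLT,Fay}. Runner removal theorems shorten this computation by comparing different quantum characteristics $e$. They began with James and Mathas \cite{JM}, and were extended to Ariki-Koike algebras by Dell'Arciprete \cite{De} and by Dell'Arciprete and Putignano \cite{DP}; see also \cite{Qin}. Moreover, the canonical basis coefficients are parabolic Kazhdan-Lusztig polynomials \cite{Ug}, and Kazhdan-Lusztig polynomials have non-recursive formulas with signs \cite{Bre}.

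In characteristic $p$ the answer is given by $p$-Kazhdan-Lusztig polynomials \cite{RW,EL}, which are computed from the ranks modulo $p$ of very large matrices. James conjectured that for $n<ep$ the answer is the same as in characteristic zero. Williamson \cite{W2} disproved this, and Speyer \cite{Sp} found a small counterexample. These results refute one proposed formula, but leave open whether there is another. We show that there is none, barring a collapse of complexity classes.

We consider two families of algebras. All parameters are written in unary.
\begin{itemize}
\item[(A)] For a fixed prime $p$, the Ariki-Koike algebras over $\overline{\F}_p$ with $q\ne1$ and $q$-connected parameters.
\item[(S)] The group algebras $\overline{\F}_p\mathfrak S_n$, for all primes $p$ and all $n<p^2$.
\end{itemize}
Our main results are the following.

\begin{thm}\label{main}
In each of the families \textup{(A)} and \textup{(S)}, computing $\dim D^{\bm\mu}_{\bi}$ is $\PS$-complete. In \textup{(A)} this remains true if we require $r=1$.
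\end{thm}

A function lies in $\Gap$ if it is the difference of the sizes of two sets of objects which can be written down and recognised in polynomial time. This covers the usual rules in terms of tableaux, lattice paths or subexpressions, with or without signs, and alternating sums of them over a Weyl group. We take it as the meaning of \emph{combinatorial formula}; compare \cite{Pak}.

\begin{thm}\label{noformula}
In either family, let $\mathrm{Dec}$ be the function $[S^{\bm\lambda}:D^{\bm\mu}]$. Then $\mathsf{PP}^{\mathrm{Dec}}=\PS$. If $\mathrm{Dec}$ lies in $\Gap$, even just for $r=1$, then $\mathsf{PP}=\PS$. The same holds for the branching multiplicities $[D^{\bm\mu}{\downarrow}:D^{\bm\nu}]$ for restriction from $n$ to $n-1$.
\end{thm}

It is expected, though not proved, that $\mathsf{PP}\neq\PS$. Hardness for a counting class would not give such a conclusion. For instance, the ordinary characters of $\mathfrak S_n$ are hard to compute \cite{IPP}, and yet they obey the Murnaghan-Nakayama rule.

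Both theorems come from an unconditional statement: ranks of essentially arbitrary matrices of exponential size occur in characters of polynomial degree $n$. Put $\Sigma=\{0,1,2\}$. For $A\colon\Sigma^k\to\{0,1\}$ and $J\subseteq\{1,\dots,k\}$, let $A_J$ be $A$ viewed as a matrix with rows indexed by $\Sigma^J$ and columns indexed by $\Sigma^{J^c}$. Set
\[\mathcal R_p(A)=\sum_{J}\rk_{\F_p}A_J.\]

\begin{thm}\label{universal}
Let $A$ be computed by a circuit of size $T$, and let $p$ be a prime. There is a bound $B$, polynomial in $T$ and $\log p$, with the following property. For every type $A$ Hecke parameter $q\in\overline{\F}_p^\times$ of quantum characteristic $e>B$ one can construct, in time polynomial in $T$, $\log p$ and $e$, an $e$-regular partition $\mu$ of some $n\leq Be$, a word $\bi$ and a positive integer $\gamma$ such that
\[\dim D^\mu_{\bi}=\gamma\,\mathcal R_p(A).\]
\end{thm}

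Two limitations should be noted. Our proof needs $e$ to grow, so it does not cover symmetric groups in a fixed characteristic. Also, hardness under polynomial-time reductions is proved for the characters; for individual decomposition numbers we obtain it only under the counting reductions of Theorem \ref{noformula}.

Our geometric starting point is due to Williamson \cite{W1,W2,W3}, who realised an Euler number on a smooth fibre as a $1\times1$ intersection form. We use the whole operator of multiplication by an Euler class, and show that it can simulate any circuit. The encoding of circuits follows Valiant \cite{Va}, and the use of auxiliary pairs in \S\ref{ss:value} was suggested by teleportation in linear optics \cite{KLM}. The number $\mathcal R_p(A)$ is the dimension of a space of partial derivatives; the complexity of such dimensions is studied in \cite{GKPT}.

The paper is organised as follows. Section \ref{s:basic} recalls the background. In Section \ref{s:programs} we introduce programs acting on flags, and realise their values in characters of simple modules. In Section \ref{s:circuits} we turn circuits into programs. Section \ref{s:main} proves the main theorems.

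\section{Basic definitions}\label{s:basic}

\subsection{The Ariki-Koike algebras}
Let $\F=\overline{\F}_p$ and $q\in\F^\times$. The \emph{quantum characteristic} $e$ is the least positive integer with $1+q+\dots+q^{e-1}=0$. Put $I=\mathbb Z/e\mathbb Z$. For $\bm s\in I^r$, the algebra $\mathcal H^{\bm s}_{r,n}$ has generators $T_0,\dots,T_{n-1}$, subject to the type $B$ braid relations and to
\[(T_0-q^{s_1})\cdots(T_0-q^{s_r})=0,\qquad (T_a+1)(T_a-q)=0\quad(a\geq1).\]
We allow $q=1$ only for $r=1$, when $e=p$ and the algebra is $\F\mathfrak S_n$.

For a module $M$ and a \emph{word} $\bi\in I^n$, let $M_{\bi}$ be the generalised eigenspace on which the Jucys-Murphy element $L_a$ has eigenvalue $q^{i_a}$ for every $a$. For $q=1$ the eigenvalue is $i_a$ instead. We say that $\bi$ is a \emph{word of $M$} if $M_{\bi}\neq0$.

The algebra is cellular \cite{DJM}, and $D^{\bm\mu}$ is the quotient of $S^{\bm\mu}$ by the radical of its bilinear form. The dimension of $S^{\bm\lambda}_{\bi}$ is the number of standard $\bm\lambda$-tableaux with residue sequence $\bi$. The characters of the simple modules are linearly independent. For $r=1$ we label the simple modules by $e$-regular partitions, so that $[S^\mu:D^\mu]=1$, and $[S^\lambda:D^\mu]=0$ unless $\mu\trianglerighteq\lambda$.

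\subsection{KLR algebras}\label{ss:klr}
By \cite{BK}, each block of $\mathcal H^{\bm s}_{r,n}$ is a quotient of a KLR algebra $R_\alpha$ of the cyclic quiver on $I$, and $M_{\bi}=e(\bi)M$. In particular the characters depend on $q$ only through $e$. If $\alpha$ is supported on $\{1,\dots,m\}$ with $m\leq e-2$, then $R_\alpha$ is a KLR algebra of a linear quiver, whose orientation is immaterial.

We use the following facts about graded simple modules, ignoring grading shifts \cite{KL,Kl,Bru}.
\begin{itemize}
\item[(K1)] Induction $M\circ N$ is left adjoint to restriction. The character of $M\circ N$ is the shuffle product of the characters of $M$ and $N$.
\item[(K2)] If $L$ is simple and $L(i)$ is the one-dimensional module with word $i$, then $L\circ L(i)$ has a simple head $\tilde f_iL$.
\item[(K3)] Let $L$ be simple, and let $a$ be maximal such that some word of $L$ ends in $i^a$. Then $L=\tilde f_i^aL'$ for a simple module $L'$. The words of $L'$ are those $\bi$ for which $\bi\,i^a$ is a word of $L$.
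\item[(K4)] Let $r=1$. If $\mu$ has more addable than removable $i$-nodes, then $\tilde f_iD^\mu=D^{\nu}$, where $\nu$ is obtained by adding the cogood $i$-node to $\mu$. This node can be found in polynomial time.
\end{itemize}
For $\bj=(j_1,\dots,j_N)$ we write $L(\bj)=\tilde f_{j_N}\cdots\tilde f_{j_1}\F$.

\subsection{Quiver flags}
Let $V$ be a complex representation of a linear quiver with arrows $a\to a+1$, and let $\alpha$ be its dimension vector. A \emph{flag of type $\bi$} is a chain of subrepresentations $0=V^0\subset\dots\subset V^N=V$ in which $V^t/V^{t-1}$ is the simple representation at $i_t$.

Let $E$ be the space of all representations on the graded vector space $V$. Let $\pi_{\bi}\colon\widetilde{\mathcal F}_{\bi}\to E$ be the projection from the smooth variety of pairs consisting of a representation and a flag of type $\bi$ in it. Write $\mathcal F_{\bi}=\pi_{\bi}^{-1}(V)$.

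\begin{prop}\label{euler}
There is a simple $R_\alpha$-module $L_V$ with the following properties. If $\mathcal F_{\bi}$ is empty, then $(L_V)_{\bi}=0$. If $\mathcal F_{\bi}$ is smooth and connected, let $\mathcal N$ be its normal bundle in the preimage of a normal slice at $V$ to the orbit of $V$. Then $\dim(L_V)_{\bi}$ is the rank of multiplication by $c_{\rm top}(\mathcal N)$ on $H^*(\mathcal F_{\bi};\F_p)$.
\end{prop}

\begin{proof}
By \cite{Mak}, $R_\alpha$ is the equivariant Ext-algebra of $\bigoplus_{\bi}\pi_{\bi*}\F$, with $e(\bi)$ the projection to the summand $\bi$. The fibres of $\pi_{\bi}$ are torus-fixed loci in Springer fibres of type $A$, so they have no odd cohomology \cite{DLP}. Hence the complexes $\pi_{\bi*}\F$ are parity, and their indecomposable summands are shifts of the parity sheaves of the orbits \cite{Mak,JMW}.

Let $\mathcal E$ be the parity sheaf of the orbit of $V$. It gives a simple module $L_V$ for which $\dim(L_V)_{\bi}$ is the number of shifts of $\mathcal E$ in $\pi_{\bi*}\F$. By \cite[\S3]{JMW}, this number is the rank of the intersection form on $H_*(\mathcal F_{\bi};\F)$, taken in the preimage of the slice. When the fibre is smooth, the self-intersection formula identifies this form with $(x,y)\mapsto\int xy\,c_{\rm top}(\mathcal N)$.
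\end{proof}

\subsection{Complexity}
We refer to \cite{AB} for the classes $\mathsf{PP}\subseteq\PS$. We call a function \emph{$\PS$-complete} if it can be computed in polynomial space, and every language in $\PS$ can be decided in polynomial time using it as an oracle.

The class $\Gap$ is closed under subtraction, uniform sums of exponentially many terms, and uniform products of polynomially many terms. A language lies in $\mathsf{PP}$ if and only if it is the set where some $\Gap$ function is positive. These facts also hold relative to an oracle \cite{FFK}.

Our \emph{circuits} have inputs and gates with values in $\Sigma$, and each gate is a function of at most two earlier values. The size counts both inputs and gates.

\section{Programs and characters of simple modules}\label{s:programs}

\subsection{Programs}
Let $W=\mathbb C^w$. A \emph{chain} is a sequence of subspaces $0\neq F^1\subsetneq\dots\subsetneq F^m=W$, called its \emph{members}. We call $F^1$ the \emph{bottom} member.

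\begin{defn}
A \emph{program} consists of $w$ and a list of instructions of the following kinds, applied in turn starting from the chain $(W)$.
\begin{itemize}
\item \emph{Insert}: add to the chain any subspace of a specified dimension which does not yet occur.
\item \emph{Forget}: delete a specified member other than $W$.
\item \emph{Cut}: record the bottom member.
\end{itemize}
The ways of executing the program form a variety $\mathcal X$, which is a tower of Grassmann bundles. The recorded members form vector bundles $S_1,\dots,S_c$ on $\mathcal X$. The \emph{value} of the program is the rank of multiplication by
\[\epsilon=c_{\rm top}(S_1^*\oplus\dots\oplus S_c^*)\]
on $H^*(\mathcal X;\F_p)$. The \emph{size} of the program is $w$ plus the number of instructions.
\end{defn}

\begin{exe}
Take $w=4$ and insert a plane. Then repeat four times: insert a line, cut twice, and forget the line. Here $\dim\mathcal X=8$, and $\int\epsilon=2$ counts the lines in $\PP^3$ meeting four general lines. So the value is $0$ if $p=2$, and $1$ otherwise.
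\end{exe}

\subsection{From programs to KLR algebras}

\begin{prop}\label{progtoklr}
From a program one can compute, in time polynomial in its size, a linear quiver, two words $\bi,\bj$ of the same content and a positive integer $\gamma$ such that $\dim L(\bj)_{\bi}$ is $\gamma$ times the value of the program.
\end{prop}

\begin{proof}
Suppose there are $T$ instructions, of which $c$ are cuts. Put $l=T+2$, and take the quiver with vertices $1-c,\dots,l$. Write $[a,b]$ for the indecomposable representation supported on the interval from $a$ to $b$. Put $M=W\otimes[1,l]$, which is projective. A subrepresentation of $M$ is a sequence $U_1\subseteq\dots\subseteq U_l\subseteq W$.

\emph{Step 1: a word for $M$.}
A chain \emph{at position $d$} is the subrepresentation with $U_a=0$ for $a\leq d$, with $U_{d+t}=F^t$ for $1\leq t\leq m$, and with $U_a=W$ for larger $a$. Begin by enlarging $0$ to the chain $(W)$ at position $l-1$. Now run the program, lowering the position by one at each insertion and after each cut. At the end, forget every member except $W$, and lower the position one step at a time to $0$.

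Each of these steps enlarges the subrepresentation. Carry it out one vertex at a time, in increasing order of the vertices, and write the letters $a^k$ whenever $\dim U_a$ grows by $k$. This gives a word $\bi_M$.

Each enlargement is of one of two kinds. Either it makes $U_a$ equal to the current $U_{a+1}$ (read as $W$ if $a=l$), and so involves no choice. Or it chooses an inserted subspace freely between its two neighbours. Hence the variety $\mathcal X'$ of flags of type $\bi_M$ in $M$ is a tower of complete flag bundles over $\mathcal X$. In particular, $H^*(\mathcal X')$ is free over $H^*(\mathcal X)$ of rank $\gamma=\prod k!$, the product being over all enlargements.

\emph{Step 2: the cuts.}
Let $d_t$ be the position at the $t$-th cut, so that $d_1>\dots>d_c\geq1$. Put
\[A_t=[t-c,d_t],\qquad V=A_1\oplus\dots\oplus A_c\oplus M,\qquad \bm a_t=(d_t,d_t-1,\dots,t-c).\]
Let $\bi$ be obtained from $\bi_M$ by inserting $\bm a_t$ at the moment of the $t$-th cut, for every $t$. Let
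\[\bj=\bm a_1\cdots\bm a_c\;l^w(l-1)^w\cdots1^w.\]
In both words, every letter which precedes $\bm a_t$ and belongs to no $\bm a_u$ is greater than $d_t$.

Consider a flag in $V$ of either type, and let $V^-\subset V^+$ be its terms just before and just after $\bm a_t$. Suppose inductively that $V^-$ contains $A_1\oplus\dots\oplus A_{t-1}$. The quotient is supported on vertices greater than $d_t$, where $A_t,\dots,A_c$ vanish. So
\[V^-=A_1\oplus\dots\oplus A_{t-1}\oplus U\qquad\text{with }U\subseteq M,\quad U_{d_t}=0.\]
At the vertex $t-c$, both $V^+$ and $V$ have dimension $t$. Hence $V^+$ contains the generator of $A_t$, and $V^+=V^-\oplus A_t$ by dimension. As $A_t$ is uniserial, the terms in between are determined.

Therefore $\mathcal F_{\bi}=\mathcal X'$, and $\mathcal F_{\bj}$ is a product of flag varieties of $W$. In both cases every flag is compatible with the direct sum decomposition of $V$.

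\emph{Step 3: the normal bundle.}
Write $\Hom^\phi$ for the bundle of linear maps which preserve the flag $\phi$. For summands $X,Y\in\{A_1,\dots,A_c,M\}$ define a class in the $K$-theory of the fibre by
\[\nu(X,Y)=\Hom(X,Y)+\sum_a\Hom^\phi(X_a,Y_{a+1})-\sum_a\Hom^\phi(X_a,Y_a).\]
The first term is the trivial bundle of homomorphisms of representations. Up to the trivial bundle $\bigoplus_a\End(V_a)$, the last two terms for $X=Y=V$ give the tangent bundle of $\widetilde{\mathcal F}_{\bi}$. The orbit of $V$ has dimension $\sum_a\dim\End(V_a)-\dim\End(V)$. It follows that the tangent bundle of the preimage of the slice restricts on the fibre to $\sum_{X,Y}\nu(X,Y)$. We compute the terms.

The orbit of $M$ is open, so the same formula for $M$ alone shows that $\nu(M,M)$ is the tangent bundle of the fibre.

The class $\nu(A_t,A_u)$ equals $\Hom(A_t,A_u)$ if $t<u$, and $\Ext^1(A_t,A_u)$ if $t\geq u$. These vanish, because the intervals are strictly nested.

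Finally, let $U$ be as in Step 2, and put $U_a=0$ for $a\leq0$. Then $\Hom^\phi((A_t)_a,M_b)=U_b$ and $\Hom^\phi(M_b,(A_t)_a)=(M_b/U_b)^*$. Also $\Hom(A_t,M)=0$ and $\Hom(M,A_t)=W^*$. The sums telescope, giving
\[\nu(A_t,M)=U_{d_t+1},\qquad \nu(M,A_t)=W^*-(W/U_{d_t})^*=0.\]
For the word $\bi$ we have $U_{d_t+1}=S_t$, and for $\bj$ we have $U=0$. Thus $\mathcal N$ has the same class and rank as $\bigoplus_tS_t$ in the first case, and is zero in the second. By Proposition \ref{euler}, $\dim(L_V)_{\bi}$ is $\gamma$ times the value, and $\bj$ is a word of $L_V$.

\emph{Step 4: identifying $L_V$.}
Read $\bj$ from the right in blocks: first $1^w,\dots,l^w$, and then one letter at a time. For each block $a^k$, the number $k$ is the multiplicity of the simple representation at $a$ in the head of the subrepresentation that remains. So the next subrepresentation is uniquely determined, and no flag which agrees with $\bj$ to the right of this block has $a^{k+1}$ in its place. Every word of $L_V$ is the type of a flag in $V$. Repeated use of (K3) now gives $L_V=L(\bj)$.
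\end{proof}

\subsection{From KLR algebras to partitions}
We now pass to $r=1$. The quantum characteristic enters only through the number of empty runners on an abacus.

\begin{prop}\label{klrtopart}
Let $\bi,\bj\in\{1,\dots,m\}^N$ have the same content, and let $e\geq m+2$. In time polynomial in $N$ and $e$ one can compute an $e$-regular partition $\mu$ of some $n\leq5N^2m^3e$, a word $\bk$ and a positive integer $\gamma'$ such that
\[\dim D^\mu_{\bk\bi}=\gamma'\dim L(\bj)_{\bi}.\]
\end{prop}

\begin{proof}
Take an abacus with $e$ runners. Put $2N(m-a)$ beads as high as possible on runner $a$ for $0\leq a\leq m$, and leave the other runners empty. This displays an $e$-core $\kappa$ with $|\kappa|\leq4N^2m^3e$. Translating all residues changes nothing, so we take the charge to be the number of beads. For $1\leq a\leq m$, the core $\kappa$ then has $2N$ addable $a$-nodes and no removable $a$-nodes. The module $D^\kappa=S^\kappa$ is the only simple module in its block.

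Put $D_0=D^\kappa$ and $D_t=\tilde f_{j_t}D_{t-1}$. Adding one node lowers the number of addable minus removable $a$-nodes by at most $2$. So (K4) applies at each of the $N$ steps, and $D_N=D^\mu$ for a partition $\mu$ which we can compute.

Let $\alpha$ be the content of $\kappa$, and let $\beta_t$ be the content of $(j_1,\dots,j_t)$. We claim that the restriction of $D_t$ to $R_\alpha\otimes R_{\beta_t}$ is $D^\kappa\boxtimes L(j_1,\dots,j_t)$. This is clear for $t=0$.

By adjunction, the restriction of $D_t$ contains $D_{t-1}\boxtimes L(j_t)$. So its restriction to $R_\alpha\otimes R_{\beta_t}$ is non-zero, and has a simple submodule $D^\kappa\boxtimes L$. Then $D_t$ is a quotient of $D^\kappa\circ L$. No word of $D^\kappa$ ends in a letter from $\{1,\dots,m\}$, so by (K1) the restriction of $D^\kappa\circ L$ is exactly $D^\kappa\boxtimes L$. The same therefore holds for $D_t$. By induction, the restriction of $L$ contains $L(j_1,\dots,j_{t-1})\boxtimes L(j_t)$, and (K2) proves the claim.

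It remains to choose $\bk$ so that $\gamma'=\dim S^\kappa_{\bk}$ is known and non-zero. Removing all the removable nodes of one residue from a core leaves a core. Repeat this until nothing is left, and let $\bk$ list the residues removed, in reverse order. Counting standard tableaux shows that $\gamma'$ is the product of the factorials of the numbers of nodes removed at each stage.
\end{proof}

\section{Simulation of circuits}\label{s:circuits}

In this section cohomology has coefficients in $\F_p$, and we halve all degrees.

\subsection{Products of linear forms}
Let $Y$ be a product of projective lines. Then $H^*(Y)$ is generated by the hyperplane classes of the factors, which have square zero. We call these classes \emph{variables}.

\begin{defn}
A \emph{presentation} of $P\in H^*(Y)$ consists of a product $X$ of projective spaces and classes $\ell_1,\dots,\ell_c\in H^*(Y\times X)$ of degree one such that $P=\int_X\ell_1\cdots\ell_c$. Its \emph{size} is $c+\dim X$, and its \emph{degree} is $c-\dim X$.
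\end{defn}

From presentations of several classes we obtain a presentation of their product. From a presentation of a class we obtain one of its integral over some of the variables.

\begin{lem}\label{sums}
A sum of $Q\geq1$ monomials of degree $d\geq1$ in the variables has a presentation of degree $d$ and size $O(Qd)$.
\end{lem}

\begin{proof}
For variables $u,v$ we have $(h+u)(h-v)(h-u+v)=h^3+uvh$. So if $h$ is the hyperplane class of $\PP^{3Q-2}$, then
\[\sum_{a=1}^Qu_av_a=\int_{\PP^{3Q-2}}\prod_{a=1}^Q(h+u_a)(h-v_a)(h-u_a+v_a).\]
This proves the case $d=2$. Next, integrating over new variables $t_i$, we have
\[u_1\cdots u_d+v_1\cdots v_d=\int\prod_{i\in\mathbb Z/d\mathbb Z}(t_iu_i+t_{i+1}v_i),\]
since each $t_i$ must be used exactly once. This proves the case $Q=2$.

In general take new variables $t_{a,i}$, and put $\theta_a=\prod_{i=1}^dt_{a,i}$. As $\theta_a^2=0$, we have $\prod_{a<Q}(\theta_a+\theta_{a+1})=\sum_a\prod_{b\neq a}\theta_b$. Hence
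\[\sum_{a=1}^Q\prod_{i=1}^du_{a,i}=\int\prod_{i=1}^d\Big(\sum_{a=1}^Qt_{a,i}u_{a,i}\Big)\prod_{a=1}^{Q-1}(\theta_a+\theta_{a+1}).\]
Each factor on the right is covered by one of the first two cases.
\end{proof}

For two triples of variables $y=(y_a)_{a\in\Sigma}$ and $z=(z_a)_{a\in\Sigma}$, put
\[\beta(y,z)=\sum_{a\in\Sigma}\prod_{b\neq a}y_bz_b.\]
Integrating over all six variables gives $\int\beta(y,z)\,y_az_b=\delta_{ab}$.

\begin{lem}\label{circuit}
If $A\colon\Sigma^k\to\{0,1\}$ is computed by a circuit of size $T$, then
\[P_A=\sum_{u\in\Sigma^k}A(u)\,y_{1,u_1}\cdots y_{k,u_k}\]
has a presentation of degree $k$ which can be constructed in time polynomial in $T$.
\end{lem}

\begin{proof}
Take one $\Sigma$-valued unknown for each input and each gate. Impose one constraint for each gate, describing its value, and one more saying that the output is $1$. An input $u$ extends to exactly $A(u)$ solutions.

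For each occurrence $\iota$ of an unknown in a constraint, take two new triples of variables $v_\iota,v'_\iota$. Multiply together the following factors.
\begin{itemize}
\item For each occurrence $\iota$, the factor $\beta(v_\iota,v'_\iota)$.
\item For each unknown, the factor $\sum_a\prod_\iota v_{\iota,a}$, with the product over its occurrences. For the $j$-th input, the term indexed by $a$ is also multiplied by $y_{j,a}$.
\item For each constraint, the factor $\sum\prod_\iota v'_{\iota,a_\iota}$, summed over the at most nine tuples $(a_\iota)$ which satisfy it.
\end{itemize}
Integrating over the new variables leaves one term for each solution, and so gives $P_A$. Now apply Lemma \ref{sums} to each factor.
\end{proof}

\subsection{Scripts}
We next describe some composite instructions by their effect on the total Segre classes $s(F^t)=c(F^t)^{-1}$ of the members of a chain.

\begin{defn}
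A \emph{script} acts on a product $\PP$ of projective spaces and a list $(s^1,\dots,s^m)$ of elements of $H^*(\PP)$ with $s^m=1$. Initially $\PP$ is a point and the list is $(1)$. The operations are as follows.
\begin{itemize}
\item \emph{New}: multiply $\PP$ by some $\PP^b$ with $b\geq1$, and put $1+h$ at the start of the list, where $h$ is the new hyperplane class.
\item \emph{Copy $s^j$}: replace the list by $(s^j,\ s^1s^j,\dots,s^{j-1}s^j,\ s^j,\dots,s^m)$.
\item \emph{Delete} an entry other than the last.
\item \emph{Record} the first entry. This is allowed when $m>1$.
\end{itemize}
Let $\PP$ be the final product and $s^{(1)},\dots,s^{(c)}$ the recorded classes, and write $s_a^{(i)}$ for the component of $s^{(i)}$ of degree $a$. Define a linear form $\tau$ on the ring $\mathcal T=H^*(\PP)[\zeta_1,\dots,\zeta_c]$, with $\deg\zeta_i=1$, by
\[\tau\big(x\,\zeta_1^{a_1}\cdots\zeta_c^{a_c}\big)=\int_{\PP}x\,s^{(1)}_{a_1+1}\cdots s^{(c)}_{a_c+1}.\]
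The \emph{value} of the script is the rank of the bilinear form $(\sigma,\sigma')\mapsto\tau(\sigma\sigma')$.
\end{defn}

\begin{prop}\label{compile}
From a script with $T$ operations one can construct a program with the same value, in time polynomial in $T$ and $\dim\PP$.
\end{prop}

\begin{proof}
Choose a general hyperplane of $W$ for each cut of a program, and let $Z\subseteq\mathcal X$ be the locus where every recorded member lies in its hyperplane. This is the zero locus of a general section of a globally generated bundle, so it is smooth and has class $\epsilon$. By Poincar\'e duality, the value of the program is the rank of $(\sigma,\sigma')\mapsto\int_Z\sigma\sigma'$ on $H^*(\mathcal X)$. We construct a program for which, on $Z$, the members of the chain are bundles pulled back from $\PP$ whose Segre classes form the current list.

\emph{Ranks.} Put $\rho=\dim\PP+1$ and $w=(\rho+1)(T+1)$. Call an entry created by \emph{Copy} a child of the entry copied, and an entry created by \emph{New} a child of the last entry. When an entry is created, give it the rank $\rho\delta$, where $\delta$ counts the entry itself and all its descendants in the script.

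The \emph{gap} of a member is its rank minus the rank of the member below it; the gap of the bottom member is its rank. In the constructions which follow, creating a child of rank $d$ lowers the gap of the parent by $d$ for \emph{Copy}, and by $d+1$ for \emph{New}. No other gap is lowered. Hence after each operation every gap is at least $\rho$.

\emph{Copy $s^j$, with rank $d$.} Put $F^0=0$. For $t=j-1,\dots,1,0$ in turn, insert a subspace $G^t\supset F^t$ of dimension $\dim F^t+d$, and then forget $F^t$ if $t>0$. The chain becomes
\[G^0\subset G^1\subset\dots\subset G^{j-1}\subset F^j\subset\dots\subset W.\]
Now cut $\dim F^j-d$ times. On $Z$ this requires $G^0$ to lie in a general subspace $\Pi$ of codimension $\dim F^j-d$.

The Schubert condition that $F^j\to W/\Pi$ is not surjective has codimension $d+1$. The condition that $F^{j-1}\to W/\Pi$ is not injective has codimension one more than the new gap of $F^j$. Both numbers exceed $\dim\PP$, so by Kleiman's transversality theorem neither condition holds at any point of $\PP$. Therefore $G^0=F^j\cap\Pi$ and $G^t=F^t\oplus G^0$. Since $F^j/G^0\cong W/\Pi$ is trivial, $s(G^0)=s^j$ and $s(G^t)=s^ts^j$, as required.

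\emph{New, with factor $\PP^b$ and rank $d$.} Apply the previous construction to $W$ with rank $d+1$. This gives a constant bottom member $C$, and does not change the other Segre classes. Insert $C'\subset C$ of dimension $d-b$ and cut $b+1$ times, which makes $C'$ constant. Insert a subspace $G$ of dimension $d$ between $C'$ and $C$, and forget $C'$ and $C$. Then $G$ ranges over $\PP^b$, and $s(G)=c(C/G)=1+h$.

\emph{Delete.} Forget the corresponding member.

\emph{Record.} Let $S$ be the bottom member. Insert a line in $S$, cut $\rk S$ times, and forget the line.

Let $S^{(1)},\dots,S^{(c)}$ be the bundles on $\PP$ which occur in the \emph{Record} operations, and consider the fibre product over $\PP$ of the bundles of lines in them. Let $\zeta_i$ be the first Chern class of the dual of the $i$-th line. The description above identifies $Z$ with the zero locus of a general section in this fibre product, of class $\prod_i\zeta_i^{\rk S^{(i)}}$. The push-forward to $\PP$ of $\zeta_i^{\rk S^{(i)}+a}$ from the $i$-th bundle is $s^{(i)}_{a+1}$. So integration over $Z$ induces the form $\tau$ on $\mathcal T$.

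Finally, $H^*(\mathcal X)$ is generated by the Chern classes of the inserted subspaces. These restrict to classes from $\PP$, among them all the hyperplane classes up to sign, and to the classes $-\zeta_i$. Hence $H^*(\mathcal X)$ and $\mathcal T$ have the same image in $H^*(Z)$, and the two values agree.
\end{proof}

\begin{lem}\label{linear}
Let the list be $(s^1,\dots,s^m)$, let $t<m$, and let $\ell$ be an $\F_p$-linear combination of the degree one components of $s^1,\dots,s^t$. There is a sequence of $O(t\log p)$ operations with the following properties.
\begin{enumerate}
\item It records exactly one class. This class is a product of powers of $s^1,\dots,s^t$, and its degree one component is $\ell$.
\item Its net effect on the list is to multiply each $s^i$ with $i<t$ by powers of $s^{i+1},\dots,s^t$.
\end{enumerate}
\end{lem}

\begin{proof}
Copy the last entry, so that the list starts with a new entry $g=1$. Copying $s^j$ and deleting the copy multiplies each of $g,s^1,\dots,s^{j-1}$ by $s^j$. Copying $g$ twice turns $(g,\dots)$ into $(g,g^2,g,\dots)$, so after two deletions we have squared $g$.

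Let $b$ be the number of binary digits of $p-1$. By Horner's rule, $O(b)$ of these steps replace $g$ by $g^{2^{b-1}}(s^j)^{c_j}$, for any chosen $0\leq c_j<p$. Do this for $j=1,\dots,t$ in order, noting that $s^j$ is still unchanged when its turn comes. Since $2^{b-1}$ is invertible modulo $p$, also when $p=2$, we can choose the $c_j$ so that the degree one component of $g$ is $\ell$. Record $g$ and delete it.
\end{proof}

The degree one components of the list are easy to keep track of, and by (2) the span of the first $t$ of them does not change. So the lemma can be applied repeatedly.

\subsection{The value of a circuit}\label{ss:value}
Lemma \ref{linear} controls only the degree one component of each recorded class. The next proof makes the higher components irrelevant. It is here that we need relations which hold only modulo $p$.

\begin{prop}\label{value}
From a circuit of size $T$ computing $A\colon\Sigma^k\to\{0,1\}$ one can construct a program with value $\mathcal R_p(A)$, in time polynomial in $T$ and $\log p$.
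\end{prop}

\begin{proof}
By Proposition \ref{compile} it is enough to construct a script. For $1\leq j\leq k$ let $Y_j=(\PP^1)^3$, with variables $y_j=(y_{j,a})_{a\in\Sigma}$, and put $Y=\prod_jY_j$. Take three more variables $z_j$, and use Lemma \ref{sums} to choose a presentation of $\beta(y_j,z_j)$. Let $X_j$ be the product of its auxiliary space and the three lines carrying $z_j$. By Lemma \ref{circuit}, choose also a presentation of $P_A\in H^*(Y)$, with auxiliary space $X_0$.

For $j=1,\dots,k$ in turn, do the following. Create the factors of $Y_j$, and then those of $X_j$. Apply Lemma \ref{linear} to these new entries, once for each linear form in the presentation of $\beta(y_j,z_j)$. Then delete the entries belonging to $X_j$. The classes recorded in this stage lie in $H^*(Y_j\times X_j)$. By Lemma \ref{linear}(2), the three surviving entries lie in $H^*(Y_j)$, and their degree one components span the same space as the variables $y_j$.

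Finally create the factors of $X_0$, and apply Lemma \ref{linear} once for each linear form in the presentation of $P_A$. The classes recorded in this last stage lie in $H^*(Y\times X_0)$.

We have $\mathcal T=\mathcal T_0\otimes\mathcal T_1\otimes\dots\otimes\mathcal T_k$. Here $\mathcal T_j$, for $j\geq1$, is generated by $H^*(Y_j\times X_j)$ and the $\zeta_i$ of stage $j$. The ring $\mathcal T_0$ is generated by $H^*(X_0)$ and the $\zeta_i$ of the last stage. Define linear maps
\[\pi_j\colon\mathcal T_j\to H^*(Y_j)\quad(j\geq1),\qquad\pi_0\colon\mathcal T_0\to H^*(Y)\]
by sending $x\prod_i\zeta_i^{a_i}$ to $\int_{X_j}x\prod_is^{(i)}_{a_i+1}$, where $i$ runs over the records of the relevant stage. Then
\begin{equation}\label{factor}
\tau(\sigma_0\sigma_1\cdots\sigma_k)=\int_Y\pi_0(\sigma_0)\,\pi_1(\sigma_1)\cdots\pi_k(\sigma_k).
\end{equation}
The map $\pi_0$ raises degree by $k$, and $\pi_0(1)=P_A$. For $j\geq1$ the map $\pi_j$ raises degree by $4-3=1$. Integrating $\beta(y_j,z_j)$ and $z_{j,a}\beta(y_j,z_j)$ over $z_j$ gives
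\[\pi_j(1)=0,\qquad\pi_j(z_{j,a})=y_{j,a}^*:=\prod_{b\neq a}y_{j,b}.\]

Suppose that the $\sigma_j$ are homogeneous and that \eqref{factor} is non-zero. Then $\deg\sigma_j\geq1$ for $j\geq1$, and
\[(k+\deg\sigma_0)+\sum_{j=1}^k(1+\deg\sigma_j)=\dim Y=3k.\]
This forces $\deg\sigma_0=0$, and $\deg\sigma_j=1$ for all $j\geq1$.

Let $\Lambda_j$ be the span of the three classes $y^*_{j,a}$, and make $\F_p\oplus\Lambda_j$ a ring by setting $\Lambda_j^2=0$. There is a ring surjection $\mathcal T_j\to\F_p\oplus\Lambda_j$ which is $\pi_j$ in degree one and zero in higher degrees. Map $\mathcal T_0$ to $\F_p$ by killing positive degrees. We have shown that $\tau$ factors through the resulting surjection
\[\mathcal T\longrightarrow\bigotimes_{j=1}^k(\F_p\oplus\Lambda_j)=\bigoplus_{J\subseteq\{1,\dots,k\}}\ \bigotimes_{j\in J}\Lambda_j.\]
The induced form vanishes unless $J=\{1,\dots,k\}$, and it takes $y^*_{1,u_1}\otimes\dots\otimes y^*_{k,u_k}$ to $A(u)$. So the associated bilinear form pairs the summand $J$ only with the summand $J^c$, and does so by the matrix $A_J$. Its rank is $\mathcal R_p(A)$.
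\end{proof}

\section{The main theorems}\label{s:main}

Two preliminary results remain. The first extracts a long computation from $\mathcal R_p$.

\begin{lem}\label{hard}
Let $\mathcal L\in\PS$. From a string $x$ one can construct, in polynomial time, an integer $k$ and circuits computing $A^0,A^1\colon\Sigma^{2k}\to\{0,1\}$ such that, for every prime $p$,
\[\mathcal R_p(A^1)-\mathcal R_p(A^0)=\begin{cases}(2^k-2)^2-2&\text{if }x\in\mathcal L,\\(2^k-2)^2+2&\text{if }x\notin\mathcal L.\end{cases}\]
\end{lem}

\begin{proof}
Take a deterministic machine which decides $\mathcal L$ in polynomial space. Add a binary clock, so that on input $x$ it runs for a fixed even number of steps, and arrange that it has a single accepting final configuration. Encode configurations by $\{0,1\}^k$, with $s$ the initial one and $t$ the accepting one. Let $N$ be the matrix with $N_{uv}=1$ if $v$ is the successor of $u$, and $N_{uv}=0$ otherwise. The clock makes $N$ nilpotent. The $(s,t)$ entry $\chi$ of $(1+N)^{-1}=\sum_i(-N)^i$ is $1$ if $x\in\mathcal L$, and $0$ otherwise.

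Let $*=(2,\dots,2)\in\Sigma^k$. For $z\in\{0,1\}$ define $A^z$ on $\Sigma^k\times\Sigma^k$ by
\[A^z(u,v)=(1+N)_{uv}\quad(u,v\in\{0,1\}^k),\qquad A^z(*,s)=A^z(t,*)=1,\qquad A^z(*,*)=z,\]
with all other values zero. These functions have circuits of polynomial size.

Write $J=J_1\sqcup J_2$ according to the two halves of the coordinates. Call $J_i$ \emph{proper} if it is neither empty nor a whole half. We compare the ranks of $A^1_J$ and $A^0_J$, which differ only in the entry $(*,*)$.

If $J_1$ and $J_2$ are both proper, then no other non-zero entry lies in the row or the column of $(*,*)$. So the rank goes up by one. There are $(2^k-2)^2$ such sets $J$.

Suppose that $J_1$ is proper and $J_2$ is a whole half. The entries $(*,*)$ and $(*,s)$ lie in the same column and in different rows, and these rows have no other non-zero entries. So the rank does not change. The other cases in which exactly one $J_i$ is proper follow by transposing, or by using $(t,*)$.

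If $J$ or $J^c$ is empty, both ranks are $1$. In the two remaining cases $J$ is one of the halves. Apart from zero rows and columns, $A^z_J$ or its transpose is then the invertible matrix $1+N$ with one row and one column added, and the Schur complement is $z-\chi$. So the rank goes down by one if $\chi=1$, and up by one if $\chi=0$.
\end{proof}

\begin{lem}\label{upper}
In the families \textup{(A)} and \textup{(S)}, the numbers $\dim D^{\bm\mu}_{\bi}$, the decomposition numbers and the branching multiplicities can be computed in polynomial space.
\end{lem}

\begin{proof}
Sums, products, ranks and solutions of linear systems, over finite fields and over $\mathbb Q$, have uniform circuits of depth polylogarithmic in the size of the matrices \cite{BGH,Mul}. Depth can be traded for space \cite{Bor}. So a polynomially deep composition of these operations, on matrices of exponential size, can be evaluated in polynomial space, by recomputing entries whenever they are needed.

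We work over $\F_p(q)$, which has degree less than $e$. The algebra has a basis of $r^nn!$ elements $L_1^{a_1}\cdots L_n^{a_n}T_w$ \cite{AK}, on which the action of the generators can be computed in polynomial time. The operations above then give the cellular basis of \cite{DJM}, the Gram matrix $G$ of $S^{\bm\mu}$, and the matrices of the $L_a$ on $S^{\bm\mu}$. The operator
\[\Theta=\prod_{a=1}^n\prod_{j\neq i_a}(L_a-q^j)^{\dim S^{\bm\mu}},\]
with $j$ in place of $q^j$ if $q=1$, has image $S^{\bm\mu}_{\bi}$. It can be found by repeated squaring, and $\dim D^{\bm\mu}_{\bi}=\rk(G\Theta)$. Since the simple characters are linearly independent, the decomposition numbers and the branching multiplicities are then obtained by solving linear systems over $\mathbb Q$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{universal}]
Proposition \ref{value} gives a program with value $\mathcal R_p(A)$. Proposition \ref{progtoklr} turns it into two words of some length $N$ on a linear quiver with $m$ vertices, where $N$ and $m$ are bounded by a polynomial in $T$ and $\log p$. Renumber the vertices as $1,\dots,m$, take $B\geq5N^2m^3$, and apply Proposition \ref{klrtopart}.
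\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound is Lemma \ref{upper}. Given $\mathcal L\in\PS$ and a string $x$, construct the circuits of Lemma \ref{hard}, and let $B$ be a bound as in Theorem \ref{universal} for both of them.

In the family (A), let $e$ be the least integer greater than $B$ which is prime to $p$. In the family (S), take a prime $p>B$ and put $e=p$. Since $B$ is polynomial in $|x|$ and $\log p$, we can find such a prime of polynomial size. Then $n\leq Bp<p^2$, as required.

In both cases Theorem \ref{universal} gives, in polynomial time, two instances with $r=1$ and two positive integers $\gamma_0,\gamma_1$, such that the dimensions asked for are $\delta_z=\gamma_z\mathcal R_p(A^z)$ for $z=0,1$. By Lemma \ref{hard},
\begin{equation}\label{test}
x\in\mathcal L\iff\gamma_0\gamma_1(2^k-2)^2+\gamma_1\delta_0-\gamma_0\delta_1>0.
\end{equation}
So two queries decide whether $x\in\mathcal L$.
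\end{proof}

\begin{proof}[Proof of Theorem \ref{noformula}]
Lemma \ref{upper} gives $\mathsf{PP}^{\mathrm{Dec}}\subseteq\PS$. For the converse take $r=1$. Inverting the unitriangular part of the decomposition matrix gives
\[\dim D^\mu_{\bi}=\sum(-1)^t\,[S^{\lambda_0}:D^{\lambda_1}]\cdots[S^{\lambda_{t-1}}:D^{\lambda_t}]\,\dim S^{\lambda_t}_{\bi},\]
summed over the chains $\mu=\lambda_0\lhd\lambda_1\lhd\dots\lhd\lambda_t$ of $e$-regular partitions of $n$. Such a chain has $t\leq n^2$, and $\dim S^{\lambda_t}_{\bi}$ counts tableaux. Hence $\dim D^\mu_{\bi}$ lies in $\Gap$ relative to the oracle $\mathrm{Dec}$, and it lies in $\Gap$ if $\mathrm{Dec}$ does. The same is then true of the expression in \eqref{test}. So every $\mathcal L\in\PS$ lies in $\mathsf{PP}^{\mathrm{Dec}}$, and it lies in $\mathsf{PP}$ if $\mathrm{Dec}\in\Gap$.

For the branching multiplicities, argue in the same way with
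\[\dim D^\mu_{\bi}=\sum\prod_{a=1}^n[D^{\mu_a}{\downarrow}:D^{\mu_{a-1}}],\]
summed over the sequences $\varnothing=\mu_0,\mu_1,\dots,\mu_n=\mu$ of $e$-regular partitions in which $\mu_a$ has the same residue content as $(i_1,\dots,i_a)$.
\end{proof}

\end{document}
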